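\documentclass[10pt,a4paper]{article}
\usepackage{times,geometry,amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\m}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\VolBB}{Vol\mathbb{B}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}

\title{Bi-Lipschitz Regularity of Three-Dimensional\\ Ricci Limit Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
McLeod and Topping, building on work of Simon and Topping, proved that a weakly noncollapsed three-dimensional Ricci limit space admits a global, locally bi-H\"older homeomorphism onto a smooth manifold. We show that there is such a homeomorphism that is locally \emph{bi-Lipschitz}, at singular as well as regular points. The Gromov-Hausdorff approximations can also be chosen bi-Lipschitz on each ball, with a constant depending only on its radius and on the curvature and volume bounds. At a regular point we obtain charts with bi-Lipschitz constant arbitrarily close to one.

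The main step is to prove that the time slices of a noncollapsed three-dimensional Ricci flow, with a lower Ricci bound and $c_0/t$ curvature decay, are uniformly bi-Lipschitz equivalent all the way down to time zero. The identity map does not achieve this. We correct it along the almost one-dimensional sets on which the volume deficit is pinched.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $(X,d,x_0)$ be the pointed Gromov-Hausdorff limit of complete Riemannian $n$-manifolds $(\m_i,g_i,x_i)$ with
\begin{equation}\label{hyp}
\Ric_{g_i}\geq-\alpha_0\qquad\text{and}\qquad \VolBB_{g_i}(x_i,1)\geq v_0>0 .
\end{equation}
Since only one unit ball is controlled, $X$ is called \emph{weakly} noncollapsed. A point of $X$ is \emph{regular} if all of its tangent cones are Euclidean. Cheeger and Colding showed that a neighbourhood of the regular set is locally bi-H\"older to a smooth manifold, and asked whether bi-Lipschitz charts exist \cite[Theorem 5.14, Remark 5.15]{CC97}; see also \cite[Open Problem 2.2]{Naber}. Colding and Naber \cite{CN} embedded almost Euclidean regions bi-Lipschitzly in a Euclidean space of higher dimension, and gave examples in which neither harmonic nor distance coordinates are bi-Lipschitz. A recent preprint of OpenAI \cite{OAI} constructs a chart with bi-Lipschitz constant $L_n$ around each \emph{regular} point of a noncollapsed $\mathrm{RCD}(K,n)$ space.

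In dimension three one can also treat singular points. Simon and Topping \cite{ST} used local Ricci flows to find bi-H\"older charts around every point, and McLeod and Topping \cite{MT} introduced pyramid Ricci flows to obtain a single locally bi-H\"older homeomorphism from all of $X$ to a smooth manifold. Their H\"older exponent depends on $\alpha_0$ and $v_0$, and deteriorates with the distance from $x_0$. We show that the exponent can be taken to be one.

\begin{theorem}[{\bf\em Ricci limit spaces are bi-Lipschitz to smooth manifolds}]\label{main}
Let $(\m_i^3,g_i,x_i)$ be complete pointed Riemannian three-manifolds satisfying \eqref{hyp} for some $\alpha_0,v_0>0$. Then a subsequence converges in the pointed Gromov-Hausdorff sense to a complete metric space $(M,d,x_0)$, where $M$ is a smooth three-manifold and, for every smooth Riemannian metric $g$ on $M$, the identity $(M,d)\to(M,d_g)$ is a homeomorphism that is bi-Lipschitz on every compact set.
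\end{theorem}

The same regularity holds, uniformly, for the approximating maps; compare the bi-H\"older maps of \cite[Theorem 1.5]{MT}.

\begin{theorem}[{\bf\em Bi-Lipschitz GH approximations}]\label{stability}
In Theorem \ref{main} we can arrange the following. For each $R>0$ there are $L=L(\alpha_0,v_0,R)$ and, for large $i$, open $L$-bi-Lipschitz embeddings $\varphi_i:\B_d(x_0,R)\to\m_i$ with $d_{g_i}(\varphi_i(x_0),x_i)\to0$ and $d_{g_i}(\varphi_i(x),\varphi_i(y))\to d(x,y)$ uniformly. For each $r<R$, the image of $\varphi_i$ contains $\B_{g_i}(x_i,r)$ once $i$ is large.
\end{theorem}

Under a lower \emph{sectional} curvature bound, bi-Lipschitz stability was announced by Perelman without a published proof; see \cite{Kap}.

A point that has $L$-bi-Lipschitz charts for every $L>1$ is necessarily regular. The converse holds too, which in our setting sharpens the constant of \cite{OAI}.

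\begin{theorem}[{\bf\em Almost isometric charts}]\label{charts}
There is a universal $C$ with the following property. If $0<\theta\leq\frac14$ and a point $x$ of the limit space in Theorem \ref{main} satisfies $\lim_{r\downarrow0}\mathcal H^3(\B_d(x,r))/(\frac{4\pi}3r^3)\geq1-\theta$, then a neighbourhood of $x$ is $(1+C\theta^{1/4})$-bi-Lipschitz to an open subset of $\R^3$. At a regular point this applies for every $\theta$.
\end{theorem}

We do not claim that the power $\frac14$ is sharp. All three results come from a statement about smooth Ricci flows. Given continuous Riemannian metrics $h$ and $h'$, we say that a homeomorphism $\Phi$ has \emph{distortion at most $L$ from $h$ to $h'$} (on a set $K$) if it is locally bi-Lipschitz and $L^{-2}h\leq\Phi^*h'\leq L^2h$ almost everywhere (on $K$).

\begin{theorem}[{\bf\em Bi-Lipschitz mollification}]\label{flow}
Given $v>0$ and $c_0\geq1$ there exist $C,T_*>0$ such that the following holds. Let $(M^3,g(t))$, $t\in[0,1]$, be a smooth Ricci flow, not necessarily complete, and let $K\subset M$ be compact, with
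\begin{equation}\label{standing}
\left\{\begin{aligned}
&\Ric_{g(t)}\geq-2\ \text{ and }\ |\Rm|_{g(t)}\leq c_0/t&&\text{on }M\times(0,1],\\
&\B_{g(0)}(x,3)\subset\subset M\ \text{ and }\ \VolBB_{g(0)}(x,1)\geq v&&\text{for all }x\in K.
\end{aligned}\right.
\end{equation}
Let $\theta\in(0,1]$ satisfy $\VolBB_{g(0)}(y,r)\geq(1-\theta)\frac{4\pi}3r^3$ whenever $d_{g(0)}(y,K)\leq1$ and $r\leq1$; the choice $\theta=1$ is always allowed. Then for each $T\in(0,\theta^3T_*]$ there is a homeomorphism $\Phi:M\to M$, with $d_{g(0)}(x,\Phi(x))\leq C\sqrt T$ for all $x$, that has distortion at most $1+C\theta^{1/4}$ from $g(0)$ to $g(T)$ on $K$.
\end{theorem}

\begin{corollary}[{\bf\em Bi-Lipschitz finiteness}]\label{finite}
Given $\alpha_0,v_0,D>0$ there are $L$ and a finite list of Riemannian manifolds such that every closed Riemannian three-manifold with $\Ric\geq-\alpha_0$, volume at least $v_0$ and diameter at most $D$ is $L$-bi-Lipschitz to a member of the list.
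\end{corollary}

The homeomorphism used in \cite{ST,MT} is the identity map between time slices. This is no better than H\"older on a soliton coming out of a cone, so it has to be corrected. We pass from $g(T)$ to $g(0)$ through metrics in which time depends on position: roughly, at the $j$th stage each point is taken back to the scale at which the volume deficit has fallen to $\theta_j=(1-\delta)^j\theta_0$. Consecutive metrics differ substantially only near sets on which the deficit is nearly constant over many scales. In Section \ref{s_deficit} we show that such a set lies close to a line at each scale, \emph{however small $\theta_j$ is}. In Section \ref{s_insert} we correct the identity by stretching radially away from the set. The corrections must have summable distortion, although the set is only flat up to a fixed small constant. This is made possible by the \emph{framing lemma} \ref{framing}, which is the main novelty.

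Several ingredients have clear ancestors. Letting time depend on position is in the spirit of the partial flows of Hochard \cite{Hochard} and the pyramid flows of \cite{MT}. Cone splitting and induction on a pinched volume ratio come from quantitative stratification \cite{ChN,CJN}, and a two-centre estimate related to the one used in Lemma \ref{alignment} is central to \cite{OAI}. The polygons in Section \ref{s_frame} resemble those of Jones \cite{Jones}, and patching coherent charts is the usual Reifenberg method, cf.\ \cite{DT}. The splitting lemma \ref{splitting} is essentially due to Hochard. We use no result from \cite{OAI}. The results that we do quote are stated in Appendix \ref{appA}.

\section{The Framing Lemma}\label{s_frame}

This section involves no Ricci flow, and $C$ denotes universal constants. For affine maps of $\R^3$ and $r>0$ we write $\|A-B\|_r:=r^{-1}|A(0)-B(0)|+|dA-dB|$. A subset of a metric space is \emph{balanced} if its nonzero distances have ratios at most $10^8$. A finite metric space is \emph{thin} if, in every balanced triangle with distinct vertices, the two shorter sides add up to at most $1+10^{-30}$ times the longest.

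Let $(E,d)$ be a finite metric space, $o\in E$ and $r_0>\operatorname{diam}E$. Put $r_k:=100^{-k}r_0$, and choose nets $\{o\}=P_0\subset P_1\subset\cdots$, with $P_k\subset E$ maximal subject to having mutual distances at least $r_k$. We think of each point as carrying Euclidean coordinates, with approximate transition maps $\tau_{pq}$. The lemma places all of these in one copy of $\R^3$, with errors that do not accumulate over the scales.

\begin{lemma}[{\bf\em Framing Lemma}]\label{framing}
There is a universal $\ep_1>0$ such that the following holds for $0<\ep\leq\ep_1$. Suppose that $E$ is thin, and that $\tau_{pq}$, for $p,q\in E$, are isometries of $\R^3$ with $\tau_{pp}=\id$, $\tau_{qp}=\tau_{pq}^{-1}$,
\begin{equation}\label{cocycle}
\big||\tau_{pq}(0)|-d(p,q)\big|\leq\ep\,d(p,q)\qquad\text{and}\qquad\|\tau_{pq}\tau_{qz}-\tau_{pz}\|_r\leq\ep
\end{equation}
whenever $\{p,q,z\}$ is balanced with diameter $r>0$. Then there are isometries $B^k_p$ of $\R^3$, for $k\geq0$ and $p\in P_k$, with $B^0_o=\id$ and
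\begin{equation}\label{coherent}
\|B^k_p\tau_{pq}-B^l_q\|_{r_j}\leq C\sqrt\ep
\end{equation}
whenever $0\leq j\leq k,l\leq j+3$, $p\in P_k$, $q\in P_l$ and $d(p,q)\leq r_j$.
\end{lemma}

We need an elementary fact about polygons.

\begin{lemma}\label{polygon}
Let $x_0,\dots,x_m\in\R^3$, $2\leq m\leq500$, be a polygon whose links have lengths in $[r/200,5r]$ and mutual angles at most $\frac1{10}$. Let $\zeta>0$ be sufficiently small. Suppose that $y_0$, $y_m$ and $\ell_i$ are within $\zeta r$ of $x_0$, $x_m$ and $|x_i-x_{i-1}|$ respectively, and that $|y_m-y_0|\leq\sum\ell_i$. Then there are $y_1,\dots,y_{m-1}$ with $|y_i-y_{i-1}|=\ell_i$ and $|y_i-x_i|\leq C\sqrt\zeta\,r$ for all $i$.
\end{lemma}

\begin{proof}
Let $w_i$ be the unit directions of the links and $V=\sum\ell_iw_i$, so that $|V|$ is within $C\zeta r$ of $|y_m-y_0|$. It suffices to achieve $|V|=|y_m-y_0|$ by turning each $w_i$ through at most $C\sqrt\zeta$, since a small rotation then finishes the job. To increase $|V|$, turn each $w_i$ towards $e=V/|V|$ through an angle $\xi$, stopping if it reaches $e$. Either they all reach $e$, giving length $\sum\ell_i$, or the $e$-component of the sum grows by at least $\xi^2r/C$. To decrease $|V|$ by at least $\xi^2r/C$, increase the angle between $w_1$ and $\sum_{i\geq2}\ell_iw_i$ by $\xi$. Now apply the intermediate value theorem.
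\end{proof}

\begin{proof}[Proof of Lemma \ref{framing}]
We place the nets in $\R^3$ one after another, never making an edge longer than it is in $E$. The triangle inequality then lets us refine an edge with no error at all in the lengths. To control directions at an old vertex as well, we need some spare length, and we hold this in a \emph{reserve}. Set $\kappa:=C_1\ep$, where the universal constant $C_1$ is chosen in Step 3.

\medskip\noindent\emph{Step 1: Edges and chains.}
By \eqref{cocycle}, if $Z$ is balanced and $p\in Z$, then $q\mapsto\tau_{pq}(0)$ changes distances in $Z$ by at most $C\ep\operatorname{diam}Z$. Apply thinness to the triangles that contain a diameter of $Z$. For small $\ep_1$ we find that all differences of image points make an angle less than $\frac1{100}$ with one line. So $Z$ is linearly ordered, up to reversal, and $z$ lies strictly between $p$ and $q$ precisely when $\max\{d(p,z),d(z,q)\}<d(p,q)$. This applies to the part of $P_{k+1}$ in any ball of radius $20r_k$.

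A \emph{$k$-edge} is a pair $I=pq$ of distinct points of $P_k$ with $d(p,q)\leq4r_k$ and no point of $P_k$ between them. A vertex has at most one $k$-edge on each side. When passing from level $k$ to level $k+1$, we write $r=r_k$ and call points of $P_k$ \emph{old} and other points of $P_{k+1}$ \emph{new}. List the points of $P_{k+1}$ from $p$ to $q$ in order as $p=p_0,\dots,p_m=q$, so that $m\leq500$. There are three kinds of \emph{chain}.
\begin{itemize}
\item If every link $p_{i-1}p_i$ is a $(k+1)$-edge, the list is a \emph{closed chain}. In this case $m\geq25$.
\item Otherwise we delete one link that is not a $(k+1)$-edge. This leaves two \emph{open chains}, possibly without links, starting at $p$ and at $q$.
\item If an old vertex $p$ has no $k$-edge on one side, then $p$ and the points of $P_{k+1}$ on that side at distance less than $r$ form an open chain, called a \emph{tail}.
\end{itemize}
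Each new vertex is at distance less than $r$ from an old one, and two tails facing each other are more than $2r$ apart. Hence each new vertex lies in exactly one chain, and each $(k+1)$-edge is a link of exactly one chain. A $(k+1)$-edge has at most one old endpoint.

\medskip\noindent\emph{Step 2: The inductive data.}
Let $R_{pq}$ be the linear part of $\tau_{pq}$. At level $k$ each $p\in P_k$ has a position $f_k(p)\in\R^3$ and a frame $U_k(p)\in O(3)$. Each end $p$ of a $k$-edge $I=pq$ has a frame $U(p,I)\in O(3)$ and a reserve $\sigma(p,I)\geq0$, such that
\begin{gather}
d(p,q)-3\kappa r_k\leq|f_k(p)-f_k(q)|\leq d(p,q)-\sigma(p,I)-\sigma(q,I),\label{lengths}\\
U(q,I)=U(p,I)R_{pq},\quad\text{and}\quad U(p,I)\tau_{pq}(0)\text{ is a positive multiple of }f_k(q)-f_k(p).\label{adapted}
\end{gather}
Condition \eqref{adapted} is symmetric in $p$ and $q$, because $\tau_{qp}=\tau_{pq}^{-1}$. Each vertex is assigned one of three types.
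\begin{itemize}
\item A \emph{straight} vertex $p$ has two edges $I^\pm=pp^\pm$, both of its reserves are less than $2\kappa r_{k+1}$, and
\begin{equation}\label{corner}
e_k(p):=d(p^-,p)+d(p,p^+)-d(p^-,p^+)\leq1000\,\big(\sigma(p,I^-)+\sigma(p,I^+)\big).
\end{equation}
\item At a \emph{waiting} vertex every reserve equals $\kappa r_{k+1}$.
\item At a \emph{frozen} vertex every reserve equals $\kappa r_k$.
\end{itemize}
We start with $o$ frozen, $f_0(o)=0$ and $U_0(o)=\id$.

\medskip\noindent\emph{Step 3: New positions.}
Put $h:=2\kappa r_{k+2}=\kappa r/5000$. Consider a chain $p=p_0,\dots,p_m$, and let $d_i=d(p_{i-1},p_i)$. If it is the closed chain of $I=pq$, define its \emph{excess} and \emph{credit} by
$$X:=\sum d_i-d(p,q)\geq0,\qquad\xi:=\min\{X/1000,h\}.$$
For an open chain put $\xi:=h$. We give the ends of links provisional reserves: $\xi$ at a new vertex, $\sigma(p,I)+\xi$ at a straight old vertex $p$, and $\kappa r_{k+1}$ at any other old vertex. Let $\ell_i$ be $d_i$ minus the provisional reserves at its two ends, so $0\leq d_i-\ell_i\leq2.04\,\kappa r_{k+1}$. The credits in a closed chain total at most $\min\{X,\kappa r/5\}$. With $L:=|f_k(p)-f_k(q)|$, \eqref{lengths} therefore gives
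\begin{equation}\label{surplus}
\sum\ell_i\geq L,\qquad\text{and}\qquad\sum\ell_i\geq L+0.99\,\kappa r\quad\text{if $p$ or $q$ is frozen.}
\end{equation}

Let $U$ be $U(p,I)$ if the chain comes from the edge $I$, and $U_k(p)$ if it is a tail. The \emph{model polygon} $x_i:=f_k(p)+U\tau_{pp_i}(0)$ has link lengths within $C\ep r$ of $d_i$. We call the direction of $U\tau_{pp_1}(0)$ the \emph{model direction} out of $p$. For a closed chain the model direction out of $q$ is defined in the same way from $U(q,I)$; by \eqref{cocycle} and \eqref{adapted} it is within $C\ep$ of the direction of $x_{m-1}-x_m$.

We claim that there are points $y_i$, with $y_0=f_k(p)$, and $y_m=f_k(q)$ for a closed chain, such that
\begin{enumerate}[(a)]
\item $|y_i-y_{i-1}|=\ell_i$ and $|y_i-x_i|\leq C\sqrt\kappa\,r$;
\item the polygon leaves each frozen old endpoint in the model direction;
\item if $\xi<h$, then it leaves each endpoint that is not frozen along the chord $[f_k(p),f_k(q)]$.
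\end{enumerate}
For an open chain, keep the directions of the model links. For a closed chain, let $e$ be the unit vector from $f_k(p)$ to $f_k(q)$, which by \eqref{adapted} is also the direction of $x_m-x_0$. There are three cases.

First suppose that $\xi<h$, i.e.\ $X<\kappa r/5$. Then (b) and (c) determine $y_1$ and $y_{m-1}$. Let $\phi,\phi'$ be the angles that the two end links make with $e$. Since $\ell_1,\ell_m\leq L/20$, resolving along and across $e$ gives
$$|y_{m-1}-y_1|\leq L-\ell_1-\ell_m+2\ell_1(1-\cos\phi)+2\ell_m(1-\cos\phi').$$
The last two terms vanish if neither end is frozen. Otherwise they total at most $2X+C\ep r$, because the length of the model polygon exceeds that of its chord by at most $X+C\ep r$. For large $C_1$ this is less than $0.99\,\kappa r$. So by \eqref{surplus} we can join $y_1$ to $y_{m-1}$ with links of lengths $\ell_2,\dots,\ell_{m-1}$. Both the resulting polygon and the model are longer than their chords by at most $C\kappa r$, and (a) follows.

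Next suppose that $\xi=h$ and neither end is frozen. Only (a) is required, and it follows from \eqref{surplus} and Lemma \ref{polygon}.

Finally suppose that $\xi=h$ and some end is frozen. Use the model directions at both ends. By \eqref{lengths}, $f_k(q)=x_m-\Delta e$ with $\kappa r-C\ep r\leq\Delta\leq C\kappa r$. The points $y_1$ and $y_{m-1}$ are within $0.03\,\kappa r+C\ep r$ of $x_1$ and $x_{m-1}-\Delta e$ respectively. As $x_{m-1}-x_1$ is nearly parallel to $e$, for large $C_1$ we get
$$|y_{m-1}-y_1|\leq\sum_{i=2}^{m-1}d_i-0.9\,\kappa r+0.06\,\kappa r+C\ep r\leq\sum_{i=2}^{m-1}d_i-\frac{\kappa r}5\leq\sum_{i=2}^{m-1}\ell_i .$$
Lemma \ref{polygon}, applied to $x_1,\dots,x_{m-1}$, completes the claim. We let $f_{k+1}(p_i):=y_i$, subject to one adjustment in the next step.

\medskip\noindent\emph{Step 4: New types.}
Old vertices that were waiting or frozen are now frozen. A new vertex with $\xi<h$ is straight; \eqref{corner} holds because $e_{k+1}\leq X=1000\,\xi$. Any other new vertex is waiting, and we lower its reserves to $h/2=\kappa r_{k+2}$.

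Let $p$ be a straight old vertex. If $\sigma(p,I^\pm)+\xi^\pm<h$ on both sides, then $p$ stays straight. Indeed both chains are closed, and the triangle inequality gives $e_{k+1}(p)\leq e_k(p)+X^-+X^+$, which is \eqref{corner} at the next level. Otherwise the sum is at least $h$ on one side, and $p$ becomes waiting. If there is a $(k+1)$-edge on the \emph{other} side, we slide $f_{k+1}(p)$ a distance $h/2$ along it. That edge gets shorter by $h/2$, and an edge on the first side gets longer by at most $h/2$. So we may set all reserves at $p$ to $h/2$. No other old vertex is affected. Thus \eqref{lengths} holds at level $k+1$, and the estimate on $|y_i-x_i|$ in (a) remains valid for $f_{k+1}(p_i)$.

\medskip\noindent\emph{Step 5: New frames.}
For a new vertex put $U_{k+1}(p_i):=UR_{pp_i}$. To \emph{adapt} a frame at one end of a $(k+1)$-edge means to multiply it on the left by the smallest rotation that achieves the second condition of \eqref{adapted}. The first condition then defines the frame at the other end. On an edge with two new ends we adapt $U_{k+1}$ at one of them. On an edge with an old end $p$ we adapt $U(p,I)$ if its chain comes from $I$, and $U_k(p)$ if its chain is a tail. By (a), these rotations have size at most $C\sqrt\kappa$. By (b), they are trivial at a vertex that was frozen at level $k$. For old vertices we put $U_{k+1}(p):=U_k(p)$.

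We make one exception, to prevent twisting at a vertex $p$ that stays straight. Suppose that $p$ was new at level $k_0$. While it is straight, let $U_k^\pm$ be its two edge frames, and let $a_k^\pm$ be the unit directions of $\tau_{pp^\pm}(0)$. By (c), the directions $b^\pm=U_k^\pm a_k^\pm$ do not depend on $k$. By \eqref{corner} and \eqref{cocycle}, $|a_k^++a_k^-|\leq C\sqrt\kappa$. Hence $J:=U^-_{k_0}(U^+_{k_0})^{-1}$ satisfies $|Jb^++b^-|\leq C\sqrt\kappa$. We define $U^+_{k+1}$ as above and put $U_{k+1}(p):=U^+_{k+1}$, but we obtain $U_{k+1}^-$ by adapting $JU^+_{k+1}$. Since
$$|JU^+_{k+1}a^-_{k+1}-b^-|\leq|a^-_{k+1}+a^+_{k+1}|+|Jb^++b^-|\leq C\sqrt\kappa,$$
we have $|U_l^--JU_l^+|\leq C\sqrt\kappa$ at every level $l$ at which $p$ is straight. In particular $|U^-_{k+1}-U^-_k|\leq C\sqrt\kappa$. Note that no bound on $|J-\id|$ was used here.

It follows, using \eqref{cocycle} and \eqref{adapted}, that all frames at a new vertex $p_i$ are within $C\sqrt\kappa$ of $UR_{pp_i}$. So $|J-\id|\leq C\sqrt\kappa$, and the frames at a vertex remain within $C\sqrt\kappa$ of each other for as long as it is straight. It is frozen after at most two further steps, each of which changes its frames by at most $C\sqrt\kappa$. From then on every frame at the vertex is a copy of an earlier one. Thus \emph{at every level, the frames at each vertex are within $C\sqrt\kappa$ of each other}.

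\medskip\noindent\emph{Step 6: Conclusion.}
Define $B^k_p(w):=f_k(p)+U_k(p)w$. By \eqref{lengths}, \eqref{adapted} and Step 5, $\|B_p^k\tau_{pq}-B^k_q\|_{r_k}\leq C\sqrt\kappa$ for each $k$-edge $pq$. Together with (a), this gives $\|B^k_p\tau_{pz}-B_z^{k+1}\|_{r_k}\leq C\sqrt\kappa$ whenever $p\in P_k$, $z\in P_{k+1}$ and $d(p,z)<r_k$. Given $p,q$ as in \eqref{coherent}, at most three steps of the second kind lead from each to a point of $P_j$. These two points are at most $4r_j$ apart, so they are joined by at most four $j$-edges. All the points used form a balanced set, so \eqref{coherent} follows from \eqref{cocycle}.
\end{proof}

\section{The Insertion Lemma}\label{s_insert}

In Sections \ref{s_insert}--\ref{s_flow} the flow satisfies \eqref{standing}, and constants may depend on $v$ and $c_0$. We write $d$ and $\B$ for distances and balls with respect to $g(0)$, and $d_Z$ for the distance to a set $Z$. Constructions are centred at points within distance $\frac12$ of $K$, at scales at most a constant multiple of $r_*$. Here $r_*=r_*(v,c_0)$ is so small that the estimates of Lemma \ref{basic} apply throughout. Set
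$$\Omega(x,r):=\sup\{t|\Rm|_{g(t)}(y)\ :\ y\in\B(x,r),\ 0<t\leq r^2\}\leq c_0 .$$

It is convenient to index time by a length. Let $\Gamma:=10^9$, and fix $c=c(v,c_0)\in(0,1)$ so small that
$$g^s:=g(s^2/c^2)\qquad\text{satisfies}\qquad\inj_{g^s}\geq10\Gamma^2s,\quad|\Rm|_{g^s}\leq(10\Gamma^2s)^{-2}.$$
Its distance $d_s$ satisfies $d-Cs\leq d_s\leq2d$. For a continuous function $\rho\geq0$, let $g^\rho$ be the continuous Riemannian metric equal to $g^{\rho(x)}$ at $x$. By the flow equation, if $t|\Rm|_{g(t)}(x)\leq\omega$ for $t\leq s^2/c^2$, then
\begin{equation}\label{compare}
(s'/s)^{C\omega}g^s\leq g^{s'}\leq(s/s')^{C\omega}g^s\qquad\text{at $x$, for }0<s'\leq s.
\end{equation}

At each point $p$ choose an orthonormal frame evolving by $\partial_te=\Ric(e)$. Any two choices differ by a constant orthogonal matrix. Let $G_p(x,s)\in\R^3$ be the normal coordinates of $x$ with respect to $g^s$ in this frame, so that $|G_p(x,s)|=d_s(x,p)$. For a map $Z(x,s)$ into $\R^3$, and $r>0$, write
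$$[Z]:=s^{-1}|Z|+|d_xZ|_{g^s}+|\partial_sZ|,\qquad Q(p,r):=\{(x,s):r/\Gamma\leq s\leq\Gamma r,\ d_s(x,p)\leq\Gamma r\}.$$
By the choice of $c$, the map $G_q$ is smooth on $Q(p,r)$ whenever $d(p,q)\leq r$.

\begin{lemma}\label{normal}
There is $N\geq1/c$ such that if $\Omega(p,Nr)\leq\omega$, then on $Q(p,r)$ the linear map $d_xG_p$ is $(1+C\omega)$-bi-Lipschitz and $|\partial_sG_p|\leq C\omega$. Moreover, if $d(p,q)\leq r$, then $[G_p-\tau G_q]\leq C\omega$ on $Q(p,r)$ for some isometry $\tau$ of $\R^3$.
\end{lemma}

\begin{proof}
Scale so that $r=1$. By Shi's estimates, the curvature and its first few derivatives are at most $C\omega$ on a neighbourhood of $Q(p,1)$ of definite size. The same then holds for the $s$-derivatives of the metric and connection. The Jacobi equation shows that the metric in normal coordinates is within $C\omega$ of the Euclidean metric in $C^1$. Differentiating the geodesic equation in $s$ bounds $\partial_sG_p$ and $d_x\partial_sG_p$ by $C\omega$. The same holds for $G_q$. This proves everything unless $\omega$ is small, since $d_xG_p$ is always $2$-bi-Lipschitz. For small $\omega$, the slices of $Q(p,1)$ all lie in $\B_{g^1}(p,2\Gamma)$. The transition map between the two charts at $s=1$ has second derivatives at most $C\omega$, and first derivative within $C\omega$ of $O(3)$. So it is $C\omega$-close in $C^1$ to an isometry, and we integrate in $s$.
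\end{proof}

\begin{definition}
A finite set $E\subset M$ is \emph{$\ep$-aligned up to scale $R$} if $(E,d)$ is thin and, for all $p,q\in E$ and $0<r\leq R$,
\begin{enumerate}
\item[(A1)] $|d_r(p,q)-d(p,q)|\leq\ep\max\{r,d(p,q)\}$;
\item[(A2)] if $d(p,q)\leq r$, then $[G_p-\tau G_q]\leq\ep$ on $Q(p,r)$ for some isometry $\tau$ of $\R^3$.
\end{enumerate}
\end{definition}

This does not require the curvature to be small. A subset of the axis of $\R\times(\text{an expanding soliton})$ is the example to keep in mind.

\begin{lemma}[{\bf\em Radial charts}]\label{radial}
There is $\ep_0>0$ such that the following holds for $0<\ep\leq\ep_0$. Suppose that $o\in E\subset\{d_{\bar r}(o,\cdot)\leq6\bar r\}$, that $E$ is $\ep$-aligned up to scale $100\bar r$, and that $\Omega(p,N\bar r)\leq\omega\leq c_0$ for all $p\in E$. For $E'\subset E$ and $x\in W:=\B_{g^{\bar r}}(o,10\bar r)$, let $s_{E'}(x)$ be the least $s\in[0,\bar r]$ with $d_s(x,E')\leq s$, or $\bar r$ if there is none.

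Then there are homeomorphisms $F_{E'}$ from $W$ onto the Euclidean ball of radius $10\bar r$, with distortion at most $1+C(\omega+\sqrt\ep)$ from $g^{s_{E'}}$ to the Euclidean metric, such that $F_{E'}(x)=F_{E''}(x)$ whenever $s_{E'}(x)=s_{E''}(x)$.
\end{lemma}

\begin{proof}
Put $r_0:=100\bar r$, which exceeds the diameter of $E$ by (A1). For each pair of distinct points, taken in one order, let $\tau_{pq}$ be given by (A2) with $r=d(p,q)$, and put $\tau_{qp}:=\tau_{pq}^{-1}$ and $\tau_{pp}:=\id$. For a balanced triple of diameter $s$, the sets $Q$ involved all contain $\B_{g^s}(p,s)\times\{s\}$ for each vertex $p$. So (A1) and (A2) imply \eqref{cocycle} with $C\ep$ in place of $\ep$. Let $P_k$ and $B^k_p$ be as in the framing lemma \ref{framing}.

Fix smooth functions $\zeta,\chi\geq0$, with $\zeta>0$ exactly on $(1,10^4)$, $\chi=1$ on $[0,4]$ and $\chi=0$ on $[5,\infty)$. On the tube $\mathcal T:=\{(x,s):0<s\leq\bar r,\ d_s(x,E)<2s\}$, let $A(x,s)$ be the average of the points $B^k_qG_q(x,s)$, over all $k$ and $q\in P_k$, with weights
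$$\zeta(s/r_k)\,\chi(d_s(x,q)/s).$$
Suppose that $r_{j+2}<s\leq r_{j+1}$. Only $k=j+2$ and $k=j+3$ contribute, and by (A1) the contributing points are within $11s\leq r_j$ of each other. By volume doubling there are at most $C$ of them. The weights have sum at least $1/C$, and first derivatives at most $C/s$. By \eqref{coherent} and (A2), any two contributing terms satisfy $[B^k_qG_q-B^l_{q'}G_{q'}]\leq C\sqrt\ep$ at $(x,s)$. When $j=0$ they are equally close to $B^0_oG_o=G_o$. We may therefore interpolate, using a cutoff in $s\in[\bar r/2,\bar r]$, so that $A(\cdot,\bar r)=G_o(\cdot,\bar r)$. We use this formula to define $A(\cdot,\bar r)$ on all of $W$. One more application of (A2), with $r=11s$, shows that if $(x,s)\in\mathcal T$, $p\in E$ and $d_s(x,p)<2s$, then
\begin{equation}\label{Aclose}
[A-BG_p]\leq C\sqrt\ep\quad\text{at }(x,s),\quad\text{for some isometry $B$ of }\R^3 .
\end{equation}

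Now define $F_{E'}(x):=A(x,s_{E'}(x))$ on $W\setminus E'$. The lower Ricci bound gives $\partial_sd_s\leq d_s/(2s)$, so $d_s(x,p)/s$ is strictly decreasing in $s$. Thus $s_{E'}$ is the minimum of $\bar r$ and the functions $s_p$, $p\in E'$, defined by $d_{s_p}(x,p)=s_p$. At such a point $(x,s_p(x))$ write
$$\nu=G_p/|G_p|,\qquad w=\partial_sG_p,\qquad b=1-\langle\nu,w\rangle=1-\partial_sd_s(x,p)\geq\tfrac12 .$$
By the implicit function theorem, $s_p$ is smooth away from $p$, with $ds_p=b^{-1}\langle\nu,d_xG_p\rangle$. So $x\mapsto G_p(x,s_p(x))$ has differential
$$(I+b^{-1}w\nu^{\mathsf T})\,d_xG_p .$$
The first factor has determinant $1/b>0$ and inverse $I-w\nu^{\mathsf T}$. By Lemma \ref{normal} the product is $(1+C\omega)$-bi-Lipschitz, even if $\omega$ is large. For small $\ep_0$, \eqref{Aclose} shows that the differential of $x\mapsto A(x,s_p(x))$ is $(1+C(\omega+\sqrt\ep))$-bi-Lipschitz, and has the same orientation as $d_xA$. This is the orientation of $G_o(\cdot,\bar r)$, because $d_xA(x,s)$ is invertible for every $s\in[s_p(x),\bar r]$.

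The differential of $F_{E'}$ agrees almost everywhere with that of one of these finitely many maps, or of $G_o(\cdot,\bar r)$. Since the flow is smooth at $t=0$, $F_{E'}$ extends over $E'$ as a locally Lipschitz map. It equals $G_o(\cdot,\bar r)$ outside a compact subset of $W$. Theorem \ref{top}(i), applied in these coordinates, completes the proof.
\end{proof}

\begin{lemma}[{\bf\em Insertion Lemma}]\label{insertion}
Let $\lambda\in(0,1)$ and $0<\ep\leq\ep_0$. Let $\rho:M\to(0,r_*]$ be $\frac12$-Lipschitz with respect to $d$, and let $E\subset\{d_K\leq\frac12\}$ be finite. Suppose, for each $p\in E$, that $\Omega(p,2N\rho(p))\leq\omega\leq c_0$ and that $E\cap\B(p,\lambda\rho(p))$ is $\ep$-aligned up to scale $\lambda\rho(p)$.

Then there is a homeomorphism of $M$ with distortion at most $1+C(\omega+\sqrt\ep)$ from $g^{\min\{\rho,d_E\}}$ to $g^\rho$ that moves points by at most $C\max_E\rho$. Here $C=C(v,c_0,\lambda)$.
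\end{lemma}

\begin{proof}
Let $\mu=\mu(v,c_0,\lambda)>0$ be small. Working through $E$ in order of decreasing $\rho$, select points $o_i$, with $\bar r_i:=\mu\rho(o_i)$, so that $d(o_i,o_j)\geq\max\{\bar r_i,\bar r_j\}$ and $E$ is partitioned into sets $E_i\subset\B(o_i,\bar r_i)$. By volume doubling we can colour the indices with at most $C$ colours so that balls $\B(o_i,\rho(o_i)/2)$ of the same colour are disjoint. Let $E^l$ be the union of the $E_i$ with colour at most $l$, and put $\rho^l:=\min\{\rho,d_{E^l}\}$, with $\rho^0=\rho$. It suffices to find a suitable homeomorphism from $g^{\rho^l}$ to $g^{\rho^{l-1}}$.

Let $i$ have colour $l$. For small $\mu$ we have $\B_{g^{\bar r_i}}(o_i,10\bar r_i)\subset\B(o_i,\lambda\rho(o_i)/2)$, and Lemma \ref{radial} applies to $\hat E:=E\cap\{d_{\bar r_i}(o_i,\cdot)\leq6\bar r_i\}$. Take $E':=\hat E\cap E^{l-1}$ and $E'':=\hat E\cap E^l=E'\cup E_i$. Then $F_{E'}^{-1}\circ F_{E''}$ is the identity outside $V_i:=\B_{g^{\bar r_i}}(o_i,3\bar r_i)$, and so it preserves $V_i$. Use these maps on the disjoint sets $V_i$, and the identity elsewhere.

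Points of $E\setminus\hat E$ are at distance at least $\bar r_i$ from $V_i$, and $d-Cs\leq d_s\leq2d$. So on $V_i$ the functions $s_{E'}$ and $s_{E''}$ are within a factor $C$ of $\rho^{l-1}$ and $\rho^l$ respectively. If $x$ lies in none of the $V_i$ and $p\in E^l\setminus E^{l-1}$, say $p\in E_i$, then $d(x,p)\geq\bar r_i/2$ and so $\rho(x)\leq Cd(x,p)$. Hence $\rho^l\leq\rho^{l-1}\leq C\rho^l$ at $x$, with $\rho^l(x)=\rho^{l-1}(x)$ unless $d_E(x)<\rho(x)$. Wherever a comparison is needed, then, there is $p\in E$ with $x\in\B(p,2\rho(p))$ and $\rho(x)\leq2\rho(p)$. By \eqref{compare}, each comparison costs a factor $1+C\omega$.
\end{proof}

\section{Volume Deficit and Alignment}\label{s_deficit}

Let $V(r)$ be the volume of a ball of radius $r$ in hyperbolic three-space. The \emph{volume deficit}
$$\Theta(y,r):=1-\VolBB_{g(0)}(y,r)/V(r)\in[0,1)$$
is continuous and nondecreasing in $r$, by Bishop-Gromov. We aim to show that points at which it is pinched are aligned. The pinching is measured \emph{relative} to the deficit, so we must linearise when the deficit is small. Blow-up limits are described in Lemma \ref{basic}(iii).

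\begin{lemma}[{\bf\em Linearisation}]\label{linear}
Take a sequence of flows satisfying \eqref{standing}, with points $x_i$ and positive numbers $\ell_i,\omega_i\to0$. Suppose that $\ell_i^2/\omega_i\to0$, and that $\limsup_i\Omega(x_i,R\ell_i)/\omega_i<\infty$ for every $R$. Then, along a subsequence, the blow-up at $(x_i,\ell_i)$ is static $\R^3$, and there is a Radon measure $S$ on $\R^3$, with values in the nonnegative symmetric matrices and trace $\mu$, such that:
\begin{enumerate}[(i)]
\item in the rescaled flows, $\Ric/\omega_i$ converges smoothly locally on $\R^3\times(0,\infty)$ to $e^{t\Delta}S$, and $\diver S=\frac12\nabla\mu$;
\item for each $y\in\R^3$ the function $D_y(r):=\mu(\B(y,r))/r$ is nondecreasing, and if it is constant then the vector measure $S\,(x-y)$ vanishes;
\item if $y_i\to y$ in the blow-up, then for every $r>0$,
$$\frac{\Theta(y_i,r\ell_i)}{\omega_i}\to\frac3{16\pi}\int_0^1(1-a^2)D_y(ar)\,da .$$
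\end{enumerate}
\end{lemma}

\begin{proof}
We work in the rescaled flows $g_i(t)$, which have $\Ric\geq-\alpha_i$ with $\alpha_i=2\ell_i^2=o(\omega_i)$. The limit is flat, and hence is $\R^3$. By Shi's estimates, $\Ric/\omega_i$ subconverges smoothly to some $S_t\geq0$. The quadratic terms in the evolution of $\Ric$ are $O(\omega_i^2)$, so $S_t$ solves the heat equation. The Bianchi identity gives $\diver S_t=\frac12\nabla\tr S_t$. Widder's theorem, applied to $S_t(w,w)$ for constant vectors $w$, yields $S$ and (i).

Let $D_{y,t}(r):=r^{-1}\int_{\B(y,r)}\tr S_t$ and $\nu=(x-y)/|x-y|$. The vector field $(S_t-\frac12\tr S_t)(x-y)$ has divergence $-\frac12\tr S_t$, so
\begin{equation}\label{mono}
D_{y,t}'(r)=\frac2r\int_{\partial\B(y,r)}S_t(\nu,\nu).
\end{equation}
Integrate between radii whose spheres are $\mu$-null, and let $t\downarrow0$. This shows that $D_y$ is nondecreasing, and that $S(\nu,\nu)=0$ away from $y$ if $D_y$ is constant. Since $S\geq0$, (ii) follows.

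For (iii), let $\mathcal V_i(r,t):=\frac{4\pi}3r^3-\VolBB_{g_i(t)}(y_i,r)$. For fixed $t>0$ the injectivity radius tends to infinity. By the Jacobi equation, the area element in polar coordinates at radius $b$ is
$$b^2\Big(1-\int_0^ba(1-a/b)\Ric(\nu,\nu)\,da+O(\omega_i^2)\Big).$$
Using \eqref{mono} and integrating by parts, the area deficit of the sphere, divided by $\omega_i$, tends to $\frac b2\int_0^bD_{y,t}$. Hence
\begin{equation}\label{smoothvol}
\frac{\mathcal V_i(r,t)}{\omega_i}\to\frac14\int_0^r(r^2-a^2)D_{y,t}(a)\,da,
\end{equation}
locally uniformly in $r$. As $t\downarrow0$ the right-hand side tends to the same expression with $D_y$, by monotonicity and dominated convergence. To exchange the limits, we claim that for fixed $r$, all $t\leq r^2$ and large $i$,
\begin{equation}\label{exchange}
\Big|\int_0^r\big(\mathcal V_i(a,t)-\mathcal V_i(a,0)\big)\,da\Big|\leq C\omega_i\sqrt t ,
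\end{equation}
where for the rest of this proof $C$ is any constant independent of $i$ and $t$. Granting this, we obtain (iii) after multiplication by $r^3$ and integration in $r$, because $\mathcal V_i(a,0)=\frac{4\pi}3a^3\Theta(y_i,a\ell_i)+O(\ell_i^2)$. The left-hand side of (iii) is monotone in $r$ and the right-hand side is continuous, so (iii) itself follows.

To prove \eqref{exchange}, write $\varrho=d_{g_i(t)}(y_i,\cdot)$ and $u=\mathrm{Scal}+4\alpha_i$. Then $\partial_tu\geq\Delta u$, and $|\Ric|\leq Cu\leq C\omega_i/t$ on $\{\varrho\leq2r\}$. For $0<a\leq r$ let $z=\varrho^2/(4a^2)$ and $\phi=(1-z)_+^2$. Laplacian comparison and $\partial_t\varrho\leq\alpha_i\varrho$ give, weakly,
$$(\partial_t+\Delta)\phi\geq a^{-2}\big(2z-C(1-z)\big)\mathbf 1_{\{z<1\}}\geq-Ca^{-2}\phi .$$
Therefore $\frac d{dt}\int u\phi\geq-C(a^{-2}+\omega_i/t)\int u\phi$. Integrating from time $t$ up to time $a^2$, we find for large $i$ that
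$$\int_{\{\varrho<a\}}u\leq C\omega_ia\,(a^2/t)^{1/4}\qquad\text{for }\sqrt t\leq a\leq r.$$
Sum over dyadic annuli, and use $u\leq C\omega_i/t$ on $\{\varrho<\sqrt t\}$, to get $\int_{\{\varrho<r\}}u\varrho^{-2}\leq C\omega_i/\sqrt t$. Almost everywhere, $|\partial_t\varrho|$ is at most the integral of $Cu$ along the minimising geodesic from $y_i$. In polar coordinates, Bishop-Gromov then gives $\int_{\{\varrho<r\}}|\partial_t\varrho|\leq C\int_{\{\varrho<r\}}u\varrho^{-2}$. So the Lipschitz function
$$t\mapsto\int_0^r\VolBB_{g_i(t)}(y_i,a)\,da=\int(r-\varrho)_+\,dV_{g_i(t)}$$
has derivative at most $C\omega_i/\sqrt t$ in absolute value, which is \eqref{exchange}.
\end{proof}

The first consequence is a pseudolocality estimate that is linear in the deficit.

\begin{lemma}[{\bf\em Deficit controls curvature}]\label{curvature}
If $\theta\in(0,1]$, $s\leq r_*$ and $\Theta(y,s)\leq\theta$ for all $y\in\B(x,s)$, then $\Omega(x,r)\leq C(\theta+r/s)$ for all $r\in(0,1]$.
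\end{lemma}

\begin{proof}
Otherwise there are examples with $\sup_r\Omega(x_i,r)/(\theta_i+r/s_i)\to\infty$. Choose $r_i$ achieving half of the supremum, and let $\omega_i:=\Omega(x_i,r_i)\leq c_0$. Then $\theta_i+r_i/s_i=o(\omega_i)$, and $\Omega(x_i,Rr_i)\leq2R\omega_i$ for $1\leq R\leq1/r_i$. Choose $z_i\in\B(x_i,r_i)$ and $\ell_i\leq r_i$ with $\ell_i^2|\Rm|_{g(\ell_i^2)}(z_i)\geq\omega_i/2$, and blow up at $(z_i,\ell_i)$. For each $r$ we have $\Theta(z_i,r\ell_i)\leq\theta_i=o(\omega_i)$ once $i$ is large.

If $\omega_i\to0$ along a subsequence, then Lemma \ref{linear}(iii) forces $S=0$. This contradicts (i) and the choice of $z_i$, since $|\Rm|\leq C|\Ric|$ in three dimensions. Otherwise the limit flow is not flat at time $1$. But its initial metric space is $\R^3$ by Theorem \ref{CCthm}, and the distance at time $1$ differs from the initial one by a bounded amount. So the time $1$ metric blows down to $\R^3$. By volume convergence and Bishop-Gromov it is flat, a contradiction.
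\end{proof}

When the deficit is not small we use a splitting result. It is a form of a lemma of Hochard \cite[Lemma I.3.12]{Hochard}, see also \cite[Proposition B.1]{DSS}. We include a short proof for three dimensions.

\begin{lemma}\label{splitting}
Let $(M_\infty,g(t))$ be a blow-up limit with initial distance $d_0$, and let $\gamma$ be a line in $(M_\infty,d_0)$. Then for each $t_0>0$ the flow on $[t_0,\infty)$ is the product of $\R$ with a two-dimensional flow, and $\gamma$ is a unit speed $\R$-factor.
\end{lemma}

\begin{proof}
Work with $g(t_0)$, and let $D=\beta\sqrt{c_0t_0}$, so that $d_0-D\leq d_{g(t_0)}\leq d_0$. The monotone limits $b^\pm:=\lim_{a\to\infty}(d_{g(t_0)}(\cdot,\gamma(\pm a))-a)$ are $1$-Lipschitz and superharmonic, with $b^++b^-\geq-D$ and $b^\pm(\gamma(a))\leq\mp a$. As $\Ric\geq0$, the heat flow of $b^-$ stays $1$-Lipschitz. It decreases and stays above the subharmonic function $-b^+-D$. So it converges to a harmonic $h$ with $|\nabla h|\leq1$ and $a-D\leq h(\gamma(a))\leq a$.

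Since $\gamma$ is $1$-Lipschitz, $w:=1-|\nabla h|^2\geq0$ satisfies $\int w(\gamma(a))\,da\leq2D$. By Bochner's formula $w$ is superharmonic. The reciprocal of the distance to $\gamma(0)$ is subharmonic away from $\gamma(0)$, by Laplacian comparison in dimension three. If $w\not\equiv0$, the maximum principle would thus give $w(\gamma(a))\geq1/(C|a|)$ for large $|a|$, which is not integrable. So $w\equiv0$ and $\nabla h$ is parallel.

By uniqueness of complete flows of bounded curvature \cite{CZ}, this splitting persists for $t\geq t_0$. Hence $d_{g(t)}(\gamma(a),\gamma(a'))\geq|a-a'|-D$ for all $t\geq t_0$. Since $t_0$ was arbitrary, $\gamma$ is a unit speed line for every $g(t)$. As $h(\gamma(a))-a$ is bounded, it is an $\R$-factor.
\end{proof}

\begin{lemma}[{\bf\em Alignment Lemma}]\label{alignment}
There is $\delta=\delta(v,c_0)\in(0,\frac12)$ with the following property. Let $\theta\in(0,1]$ and $s\leq r_*$, and suppose that $\Theta(y,s)\leq\theta$ for all $y\in\B(o,s)$. Let $E\subset\B(o,\delta\theta s)$ be finite, with
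$$\Theta(p,\delta\,d(p,q))\geq(1-\delta)\theta\qquad\text{for all distinct }p,q\in E.$$
Then $E$ is $\min\{\ep_0,C\sqrt\theta\}$-aligned up to scale $\delta\theta s$.
\end{lemma}

\begin{proof}
Lemma \ref{curvature} gives $\Omega(o,(N+3)\theta s)\leq C\theta$. So (A1) and (A2) hold with $\ep=C\sqrt\theta$, by Lemmas \ref{basic}(i) and \ref{normal}, whatever the value of $\delta$. It remains to prove $\ep_0$-alignment. Suppose that this fails for a sequence of examples with $\delta_i\to0$ and $\theta_i\to\theta_\infty$. For any distinct $p_i,q_i\in E_i$, the distance $\ell_i:=d(p_i,q_i)$ is at most $2\delta_i\theta_is_i$. Monotonicity of $\Theta$ therefore gives
\begin{equation}\label{pinched}
\Theta(p_i,r\ell_i)/\theta_i\to1\qquad\text{for every }r>0 .
\end{equation}

\emph{Case 1: $\theta_\infty=0$.} Only thinness can fail. Blow up at the scale of an offending triangle, and apply Lemma \ref{linear} with $\omega_i=\theta_i$. The vertices converge to noncollinear points $y_1,y_2,y_3\in\R^3$. By \eqref{pinched}, each of the monotone functions $D_{y_k}$ is a positive constant. Hence $S\,(x-y_k)=0$ for each $k$. Subtracting, we see that $S$ annihilates $y_2-y_1$ and $y_3-y_1$. So $S=(e\otimes e)\mu$, where $e$ is a unit normal to their span. Now $\diver S=\frac12\nabla\mu$ reads $(\partial_e\mu)e=\frac12\nabla\mu$, which forces $\nabla\mu=0$. Thus $\mu$ is a multiple of Lebesgue measure, and $D_{y_1}$ cannot be a positive constant.

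\emph{Case 2: $\theta_\infty>0$.} Blow up at $(p_i,\ell_i)$, with $p_i\to p$ and $q_i\to q$. By \eqref{pinched} and Theorem \ref{CCthm}, the initial metric space of the limit has volume ratio $1-\theta_\infty<1$, and is a cone both with vertex $p$ and with vertex $q$. The segment from $p$ to $q$ extends to a ray, so there are two directions at the vertex $q$ making an angle $\pi$, one of which points to $p$. This gives a line through $p$ and $q$, along which the flow splits by Lemma \ref{splitting}.

If thinness fails along a subsequence, we obtain two different such lines through $p$. The limit is then flat, and so is $\R^3$, contradicting $\theta_\infty>0$.

Otherwise (A1) or (A2) fails for some $p_i\neq q_i$ and $r_i$, and we may assume that $r_i/\ell_i$ converges in $[0,\infty]$. If the limit is $0$, then (A2) is vacuous and (A1) follows from Lemma \ref{basic}(i). If it is $\infty$, then (A1) follows from $d_r\leq2d$. In this case (A2) follows by blowing up at scale $r_i$, where $p_i$ and $q_i$ have the same limit. In the remaining case we use the product flow above. There $d_s(p,q)=d_0(p,q)$, and $G_p=\tau G_q$ for an isometry $\tau$ independent of $s$. So (A1) and (A2) hold for large $i$ by smooth convergence. Each case is a contradiction.
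\end{proof}

\section{Bi-Lipschitz Mollification - Proof of Theorem \ref{flow}}\label{s_flow}

\begin{proof}[Proof of Theorem \ref{flow}]
With $\delta$ from Lemma \ref{alignment}, set
$$\theta_0:=\min\{1,2\theta\},\qquad\theta_j:=(1-\delta)^j\theta_0,\qquad R:=2c\sqrt T/\theta_0 .$$
For small $T_*$ we have $R\leq\min\{r_*,\sqrt\theta\}$. Hence $\Theta(y,R)\leq\theta_0$ on the compact set $K_1:=\{d_K\leq1\}$. For $y\in K_1$ and $x\in M$ define
\begin{align*}
\sigma_j(y)&:=\max\{r\in(0,R]:\Theta(y,r)\leq\theta_j\},\\
s_j(x)&:=\min\Big\{R,\ \inf_{y\in K_1}\big(\sigma_j(y)+d(x,y)\big)\Big\},\\
\rho_j(x)&:=\tfrac12\min\big\{\theta_0R,\ \max\{\theta_js_j(x),d_K(x)\}\big\}.
\end{align*}
Since $g(0)$ is smooth, each $\sigma_j$ has a positive lower bound. The functions $\rho_j$ are positive, $\frac12$-Lipschitz and nonincreasing in $j$. Moreover $g^{\rho_0}=g(T)$, and $g^{\rho_j}\to g(0)$ uniformly on $K$. The theorem therefore follows from the next claim, by composing finitely many of its maps, because $\sum\theta_j^{1/4}\leq C\theta^{1/4}$ and $\sum\theta_jR\leq C\sqrt T$.

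\medskip\noindent\underline{Claim:} For each $j$ there is a homeomorphism of $M$, moving points by at most $C\theta_jR$, with distortion at most $1+C\theta_j^{1/4}$ from $g^{\rho_{j+1}}$ to $g^{\rho_j}$.

\medskip\noindent\underline{Proof:} Let $Z:=\{d_K\leq\theta_js_j\}$. Outside $Z$ we have $\rho_j=\rho_{j+1}$. For $x\in Z$ and $s=s_j(x)/2$, we have $\rho_j(x)=\theta_js$, and $\Theta(y,s)\leq\theta_j$ for all $y\in\B(x,s)$. So by Lemma \ref{curvature},
\begin{equation}\label{layercurv}
\Omega(x,2N\rho_j(x))\leq C\theta_j\qquad\text{for all }x\in Z.
\end{equation}

Let $Y:=\{y\in Z:\sigma_{j+1}(y)<R\}$, so that $\Theta(y,\sigma_{j+1}(y))=\theta_{j+1}$ on $Y$. We select $E\subset Y$ greedily. Go through the dyadic ranges of $\sigma_{j+1}$ in increasing order, and keep adding points $y$ at distance at least $2\sigma_{j+1}(y)/\delta$ from those already chosen. This produces a finite set with
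$$\delta\,d(p,q)\geq\sigma_{j+1}(p)\ \text{ for distinct }p,q\in E,\qquad d_E\leq2\sigma_{j+1}/\delta\ \text{ on }Y.$$
By the alignment lemma \ref{alignment}, for each $p\in E$ the set $E\cap\B(p,\delta\rho_j(p))$ is $\min\{\ep_0,C\sqrt{\theta_j}\}$-aligned up to scale $\delta\rho_j(p)$. In view of \eqref{layercurv}, the insertion lemma \ref{insertion} applies with $\lambda=\delta$, both to $\rho_j$ and to the smaller function $\rho_{j+1}$. It gives homeomorphisms, with the bounds in the claim,
$$\text{from }g^{\min\{\rho_j,d_E\}}\text{ to }g^{\rho_j}\qquad\text{and}\qquad\text{from }g^{\min\{\rho_{j+1},d_E\}}\text{ to }g^{\rho_{j+1}} .$$
(If $E$ is empty, both are the identity.) We compare their two domains by showing that
\begin{equation}\label{layers}
\min\{\rho_j,d_E\}\leq C\theta_j^{-1}\rho_{j+1}.
\end{equation}
We need only consider $x$ with $\rho_{j+1}(x)<\theta_j\rho_j(x)/100$. Then $x\in Z$, and the definition of $\rho_{j+1}$ gives
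$$d_K(x)<\theta_js_j(x)/100,\qquad s_{j+1}(x)\leq4\rho_{j+1}(x)/\theta_j<\theta_js_j(x)/50 .$$
Choose $y\in K_1$ with $\sigma_{j+1}(y)+d(x,y)<2s_{j+1}(x)$. Then $\sigma_{j+1}(y)<R$ and $d_K(y)\leq\theta_js_j(x)/20\leq\theta_js_j(y)$, so $y\in Y$. Consequently
$$d_E(x)\leq d(x,y)+2\sigma_{j+1}(y)/\delta\leq4s_{j+1}(x)/\delta\leq C\theta_j^{-1}\rho_{j+1}(x),$$
which proves \eqref{layers}.

Thus $\min\{\rho_j,d_E\}$ and $\min\{\rho_{j+1},d_E\}$ are within a factor $C/\theta_j$ of each other, and they agree outside $Z$. By \eqref{compare} and \eqref{layercurv}, the identity between the corresponding metrics has distortion at most $(C/\theta_j)^{C\theta_j}\leq1+C\theta_j^{1/4}$. This proves the claim and the theorem.
\end{proof}

\section{Ricci Limit Spaces}\label{s_limit}

\begin{proof}[Proof of Theorems \ref{main} and \ref{stability}]
Take the subsequence and the limit $(M,d,x_0)$ from Theorem \ref{pyramid}. Fix $R$, which we may assume is at least $1$. Take an integer $m\geq100R$, and the corresponding flows $g_i(t)$, $g(t)$ and maps $f_i$. Constants now depend on $\alpha_0$, $v_0$ and $R$.

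After a parabolic rescaling by such a constant, Bishop-Gromov lets us apply Theorem \ref{flow} to $g_i(t)$, with $K=\overline{\B_{g_i}(x_i,10R)}$ and $\theta=1$. For every small $T$ we obtain homeomorphisms $\Phi_i$ that move points by at most $C\sqrt T$, and have distortion at most $L_0$ from $g_i$ to $g_i(T)$ on $K$. Here $L_0$ is independent of $i$ and $T$. Minimising $g_i$-geodesics between points of $\B_{g_i}(x_i,2R)$ lie in the interior of $K$. For small $T$, minimising $g_i(T)$-geodesics between their images lie in the interior of $\Phi_i(K)$. So on $\B_{g_i}(x_i,2R)$ the map $\Phi_i$ is $L_0$-bi-Lipschitz from $d_{g_i}$ to $d_{g_i(T)}$.

By the Arzel\`a-Ascoli argument, a subsequence of $f_i^{-1}\circ\Phi_i\circ f_i$ converges to an $L_0$-bi-Lipschitz embedding
$$\Phi:(\B_d(x_0,R),d)\to(M,d_{g(T)})$$
that moves points by at most $C\sqrt T$. It is open, by invariance of domain. As $R$ was arbitrary, $(M,d)$ is a Lipschitz manifold. By Theorem \ref{top}(ii) there is a locally bi-Lipschitz homeomorphism from $(M,d)$ to the smooth manifold $M$. Pulling back the smooth structure by this map proves Theorem \ref{main}.

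For Theorem \ref{stability}, keep $T$ and $\Phi$ fixed. For \emph{all} large $i$, the map $\Phi_i^{-1}\circ f_i\circ\Phi$ is an open $2L_0^2$-bi-Lipschitz embedding of $\B_d(x_0,R)$, within distance $C\sqrt T$ of $f_i$. Letting $T=T_i$ tend to zero sufficiently slowly, we obtain maps $\varphi_i$ with the stated convergence. Finally, let $r<R$ and let $i$ be large. The preimage of $\B_{g_i}(x_i,r)$ lies in the compact set $\overline{\B_d(x_0,(R+r)/2)}$. So the image of $\varphi_i$ meets $\B_{g_i}(x_i,r)$ in a nonempty, open and relatively closed set, which must be the whole ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charts}]
Let $y_i\in\m_i$ converge to $x$. By volume convergence and Bishop-Gromov there is $r>0$ such that, for large $i$, every ball of radius $a\leq r$ centred in $\B_{g_i}(y_i,r)$ has volume at least $(1-2\theta)\frac{4\pi}3a^3$. Rescale so that $r\geq100$ and $\Ric_{g_i}\geq-1$. Theorem \ref{existence} provides local flows with universal constants. After a further universal rescaling, Theorem \ref{flow} applies to them with $K=\overline{\B_{g_i}(y_i,1)}$, universal $v$ and $c_0$, and $2\theta$ in place of $\theta$.

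Fix a small admissible $T$. Normal coordinates for $g_i(T)$ at $\Phi_i(y_i)$ are $(1+\theta)$-bi-Lipschitz on a ball whose radius is independent of $i$. Composing with $\Phi_i$ gives $(1+C\theta^{1/4})$-bi-Lipschitz maps into $\R^3$ from balls of a fixed radius about $y_i$. These subconverge to a map on a ball about $x$ with the same bound, and its image is open by invariance of domain.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Theorem \ref{existence}, with $s_0=D+4$, gives a flow on the whole manifold. After rescaling, Theorem \ref{flow} with $K=M$ shows that $M$ is uniformly bi-Lipschitz to $(M,g(T))$ for a uniform $T>0$. These manifolds have uniform bounds on diameter, injectivity radius, and curvature and its derivatives. By smooth compactness, each is $2$-bi-Lipschitz to one of a finite list.
\end{proof}

\appendix
\section{Appendix - Results from the Literature}\label{appA}

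\begin{theorem}[Local existence; Theorem 1.6 in \cite{ST}]\label{existence}
Let $(M^3,g_0)$ contain a ball $\B_{g_0}(x_0,s_0)\subset\subset M$, $s_0\geq4$, on which $\Ric\geq-\alpha_0$. Suppose that unit balls centred in $\B_{g_0}(x_0,s_0-1)$ have volume at least $v_0>0$. Then there is a Ricci flow on $\B_{g_0}(x_0,s_0-2)\times[0,T]$, starting at $g_0$, with $\Ric\geq-\alpha$ and $|\Rm|\leq c_0/t$. The constants $T,\alpha,c_0>0$ depend only on $\alpha_0$ and $v_0$.
\end{theorem}

\begin{theorem}[Limits of pyramid flows; Theorems 1.4 and 5.1 in \cite{MT}]\label{pyramid}
Under the hypotheses of Theorem \ref{main}, a subsequence converges to a complete space $(M,d,x_0)$, where $M$ is a smooth three-manifold whose topology is that of $d$. For each $m\in\mathbb N$ there are $C_m,\alpha_m,T_m>0$, depending only on $\alpha_0$, $v_0$ and $m$, and, for large $i$:
\begin{itemize}
\item Ricci flows $g_i(t)$ on $\B_{g_i}(x_i,m+2)\times[0,T_m]$ starting at $g_i$, and a Ricci flow $g(t)$ on $\B_d(x_0,m)\times(0,T_m]$ with $d_{g(t)}\to d$ as $t\downarrow0$, all satisfying $\Ric\geq-\alpha_m$ and $|\Rm|\leq C_m/t$;
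\item smooth embeddings $f_i:\B_d(x_0,m)\to\m_i$, with $f_i(x_0)=x_i$ and $f_i^*g_i(t)\to g(t)$ smoothly for $t>0$.
\end{itemize}
\end{theorem}

By the distance estimates in Lemmas A.7 and A.8 of \cite{MT}, the $f_i$ are Gromov-Hausdorff approximations on $\B_d(x_0,m/4)$, with errors tending to zero, both at time zero and at each small positive time.

\begin{lemma}[Basic estimates]\label{basic}
Assume \eqref{standing}. The following hold at points within distance $1$ of $K$, for sufficiently small times and distances, depending only on $v$ and $c_0$.
\begin{enumerate}[(i)]
\item \emph{(\cite[Lemmas 2.2 and 3.1]{ST})} The function $e^{-2t}d_{g(t)}(p,q)$ is nonincreasing, and $d_{g(t)}(p,q)\geq d_{g(0)}(p,q)-\beta\sqrt{c_0t}$ with $\beta$ universal. Here $c_0$ may be replaced by any bound for $t|\Rm|$ on $\B_{g(0)}(p,d_{g(0)}(p,q))$ up to time $t$.
\item \emph{(\cite[Lemma 4.1]{ST}, \cite[Lemmas A.1 and B.1]{MT})} We have $\inj_{g(t)}\geq\sqrt{t/C}$. By Shi's local estimates, if $|\Rm|\leq\omega/t$ on $\B_{g(t)}(x,\sqrt t)\times[t/2,t]$ with $\omega\leq2c_0$, then $|\nabla^k\Rm|_{g(t)}(x)\leq C_k\omega\,t^{-1-k/2}$.
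\item \emph{(Blow-ups)} Take a sequence of such flows, points $x_i$ within $\frac34$ of $K_i$, and $\ell_i\to0$. A subsequence of $(\ell_i^{-2}g_i(\ell_i^2t),x_i)$ converges smoothly to a complete flow $(M_\infty,g(t))$, $t>0$, with $\Ric\geq0$, $|\Rm|\leq c_0/t$ and $\inj\geq\sqrt{t/C}$. Under the same maps, the rescaled initial distances converge locally uniformly to a distance $d_0$ with $d_0-\beta\sqrt{c_0t}\leq d_{g(t)}\leq d_0$.
\end{enumerate}
\end{lemma}

Part (iii) follows from (i), (ii) and Hamilton's compactness theorem \cite{Ham}, as in \cite[Theorem 1.8]{ST}. A flat blow-up limit is static, so it has infinite injectivity radius and is $\R^3$.

\begin{theorem}[Colding \cite{Colding}, Cheeger-Colding \cite{CC96,CC97}]\label{CCthm}
Under noncollapsed convergence of three-manifolds with a lower Ricci bound, volumes of balls converge to the $\mathcal H^3$-measures of the limit balls. Suppose that the lower bounds tend to zero, on balls of radii tending to infinity, and that $\mathcal H^3(\B(p,r))=a\frac{4\pi}3r^3$ for all $r$ in the limit. Then the limit is a metric cone with vertex $p$, and it is $\R^3$ if $a=1$.
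\end{theorem}

Widder's theorem, in the form given in \cite{Aronson}, states that a nonnegative solution of the heat equation on $\R^n\times(0,\infty)$ equals $e^{t\Delta}\mu$ for a unique Radon measure $\mu$, to which it converges weakly as $t\downarrow0$.

\begin{theorem}[Lipschitz topology]\label{top}\
\begin{enumerate}[(i)]
\item Let $F:\R^3\to\R^3$ be Lipschitz and equal to the identity outside a compact set, with $\det dF$ bounded below by a positive constant almost everywhere. Then $F$ is a bi-Lipschitz homeomorphism.
\item \emph{(Lipschitz Hauptvermutung \cite{Tukia,TV})} Suppose that two separable metric spaces are locally bi-Lipschitz to open subsets of $\R^3$. If they are homeomorphic, then there is a locally bi-Lipschitz homeomorphism between them.
\end{enumerate}
\end{theorem}

In (i) the map is quasiregular, so by Reshetnyak's theorem it is open, discrete and sense-preserving \cite[Chapter I]{Rickman}. It has degree one, so each point has exactly one preimage. Its inverse is then quasiconformal with bounded differential, and hence Lipschitz.

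\begin{thebibliography}{99}\small
\bibitem{Aronson} D. G. Aronson, \emph{Non-negative solutions of linear parabolic equations.} Ann. Scuola Norm. Sup. Pisa {\bf 22} (1968), 607--694.
\bibitem{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products.} Ann. of Math. {\bf 144} (1996), 189--237.
\bibitem{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I.} J. Differential Geom. {\bf 46} (1997), 406--480.
\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below.} Ann. of Math. {\bf 193} (2021), 407--538.
\bibitem{ChN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets.} Invent. Math. {\bf 191} (2013), 321--339.
\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds.} J. Differential Geom. {\bf 74} (2006), 119--154.
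\bibitem{Colding} T. H. Colding, \emph{Ricci curvature and volume convergence.} Ann. of Math. {\bf 145} (1997), 477--501.
\bibitem{CN} T. H. Colding and A. Naber, \emph{Lower Ricci curvature, branching, and bi-Lipschitz structure of uniform Reifenberg spaces.} arXiv:1111.2184.
\bibitem{DT} G. David and T. Toro, \emph{Reifenberg parameterizations for sets with holes.} Mem. Amer. Math. Soc. {\bf 215} (2012).
\bibitem{DSS} A. Deruelle, F. Schulze and M. Simon, \emph{Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds.} arXiv:2203.15313.
\bibitem{Ham} R. S. Hamilton, \emph{A compactness property for solutions of the Ricci flow.} Amer. J. Math. {\bf 117} (1995), 545--572.
\bibitem{Hochard} R. Hochard, \emph{Th\'eor\`emes d'existence en temps court du flot de Ricci pour des vari\'et\'es non-compl\`etes, non-effondr\'ees, \`a courbure minor\'ee.} PhD thesis, Universit\'e de Bordeaux, 2019.
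\bibitem{Jones} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem.} Invent. Math. {\bf 102} (1990), 1--15.
\bibitem{Kap} V. Kapovitch, \emph{Perelman's stability theorem.} Surveys in Differential Geometry XI (2007), 103--136.
\bibitem{MT} A. D. McLeod and P. M. Topping, \emph{Global regularity of three-dimensional Ricci limit spaces.} Trans. Amer. Math. Soc. Ser. B {\bf 9} (2022). Numbering as in arXiv:1803.00414.
\bibitem{Naber} A. Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds.} SIGMA {\bf 16} (2020), 104.
\bibitem{OAI} OpenAI, \emph{Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces.} Preprint, 25 September 2026, \url{github.com/openai/math}.
\bibitem{Rickman} S. Rickman, \emph{Quasiregular mappings.} Springer, 1993.
\bibitem{ST} M. Simon and P. M. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces.} Geom. Topol. {\bf 25} (2021), 913--948. arXiv:1706.09490.
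\bibitem{Tukia} P. Tukia, \emph{Lipschitz approximation of homeomorphisms.} Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf 4} (1978/79), 137--144.
\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, \emph{Lipschitz and quasiconformal approximation and extension.} Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf 6} (1981), 303--342.
\end{thebibliography}
\end{document}
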